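\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{remark}[para]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{para}

\newcommand\HH{{\mathbb H}}
\newcommand\RR{{\mathbb R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ric}{Ric}

\title{The $\log(2k-1)$ Theorem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma_1,\ldots,\gamma_k$ freely generate a discrete group of
isometries of $\HH^n$, or of any complete Riemannian $n$-manifold with
$\Ric\ge-(n-1)$, and let $d_i$ be the distance through which $\gamma_i$
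moves a given point. We show that $\sum\Phi_n(d_i)\le1/2$, where
$\Phi_n(d)$ is the visual measure of a hyperbolic half-space at distance
$d/2$. The constant $1/2$ is optimal for every $n$. For $\HH^3$ this is
the $\log(2k-1)$ Theorem, which we obtain without using tameness. The
method is effective: if $0<\lambda<\log3$ and $\delta=\log3-\lambda$,
then $\lambda$ is a Margulis number for every orientable hyperbolic
$3$-manifold of volume greater than
$4000\lambda\delta^{-1}\log(3/\delta)$. An explicit bound of this kind
was previously known for $\lambda<(\log3)/2$.
\end{abstract}

\maketitle

\section{Introduction}

For an integer $n\ge2$ and a real number $d\ge0$, put
$$\Phi_n(d)=\frac{\int_{d/2}^\infty\sech^{n-1}t\,dt}
{\int_{-\infty}^\infty\sech^{n-1}t\,dt}.$$
Our main result is:

\begin{theorem}\label{main}
Let $X$ be a complete, connected Riemannian manifold of dimension
$n\ge2$ with $\Ric\ge-(n-1)$. Suppose that $\gamma_1,\ldots,\gamma_k$
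freely generate a discrete group of isometries of $X$. Let $P$ be a
point of $X$, and set $d_i=\dist(P,\gamma_iP)$. Then
$$\sum_{i=1}^k\Phi_n(d_i)\le\frac12.$$
\end{theorem}

Since $\Phi_3(d)=1/(1+e^d)$, the case $X=\HH^3$ is the $\log(2k-1)$
Theorem. That theorem originates in work of Culler and Shalen
\cite{paradoxical}, and follows from Anderson, Canary, Culler and
Shalen's result \cite[Theorem 6.1]{accs} together with the Tameness
Theorem \cite{agol,cg}. The case $X=\HH^2$ is due to He \cite{he}.

The problem settled here is to find the corresponding inequality in
higher dimensions and in variable curvature. For a classical Schottky
group whose half-spaces bisect the segments from $P$ to the points
$\gamma_i^{\pm1}P$, the inequality of Theorem \ref{main} merely says
that $2k$ disjoint spherical caps have total measure at most $1$. The
difficulty lies in treating an arbitrary discrete free group. The proof
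in dimension $3$ relies on tameness and on the deformation theory of
Kleinian groups, and neither is available when $n\ge4$.

The closest earlier results that we know of in this generality involve a
growth rate. Balacheff and Merlin \cite{bm}, extending work of Hou
\cite{hou}, showed that $\sum1/(1+e^{hd_i})\le1/2$, where $h$ is the
volume entropy. If one knows only that $\Ric\ge-(n-1)$, and in particular
if $X=\HH^n$, this gives
\begin{equation}\label{entropy}
\sum_{i=1}^k\frac1{1+e^{(n-1)d_i}}\le\frac12.
\end{equation}
Theorem \ref{main} implies (\ref{entropy}), and halves its exponent:
$\Phi_n(d)$ is comparable to $e^{-(n-1)d/2}$ for large $d$ (see Lemma
\ref{phi}). For example, when $k=2$ and $n=4$ or $5$, the lower bound for
$\max d_i$ rises from $0.366\ldots$ to $0.856\ldots$, and from
$0.274\ldots$ to $0.724\ldots$, respectively.

Theorem \ref{main} is deduced from two statements. The first makes no use
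of curvature, and the second makes no mention of free groups. We write
$\|\mu-\mu'\|$ for the supremum of $|\mu(A)-\mu'(A)|$ over all Borel sets
$A$.

\begin{proposition}\label{paradox}
Suppose that $\gamma_1,\ldots,\gamma_k$ freely generate a discrete group
of isometries of a complete, connected Riemannian manifold $X$. Then
every Borel probability measure $\mu$ on $X$ satisfies
$$\sum_{i=1}^k\big(1-\|\mu-\gamma_i\mu\|\big)\le1.$$
\end{proposition}

\begin{proposition}\label{spread}
Let $X$ be as in Theorem \ref{main}, and let $P\in X$. There are Borel
probability measures $\mu_t$ on $X$, for $t>0$, such that every isometry
$\gamma$ of $X$ satisfies
$$\limsup_{t\to\infty}\|\mu_t-\gamma\mu_t\|\le
1-2\Phi_n(\dist(P,\gamma P)).$$
\end{proposition}

Proposition \ref{paradox} is proved in Section \ref{algebra section}.
Proposition \ref{spread} and Theorem \ref{main} are proved in Section
\ref{estimate section}.

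The idea that we start from is the one behind Culler and Shalen's volume
estimates for one-cusped manifolds \cite{cusped}. Independent loops at a
point are assigned weights, decreasing with length, whose sum cannot
exceed $1/2$; so if some of the loops are short, the others are long, and
the manifold must be large. The weights come from the paradoxical
decomposition of a free group. In \cite{paradoxical} and \cite{accs} that
decomposition is applied to a Patterson measure on the sphere at
infinity, and the hard step is to relate this measure to area. We apply
it instead to the manifold $X$ itself, cut into translates of a
fundamental domain. For $X=\HH^n$ it then suffices to measure the pieces
inside a large ball. In variable curvature we measure them with the heat
kernel, and quote a comparison theorem of Kuwada and Sturm \cite{ks}.

Our next result describes the extent to which Theorem \ref{main} is
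optimal. Let $E(n,k)$ denote the infimum of $\max d_i$ over all $X$, $P$
and $\gamma_1,\ldots,\gamma_k$ as in Theorem \ref{main}, and let $D(n,k)$
denote the same infimum with $X$ required to be $\HH^n$.

\begin{theorem}\label{sharp}
Let $n\ge2$ be an integer.
\begin{enumerate}
\item The constant $1/2$ in Theorem \ref{main} cannot be lowered, even
for classical Schottky groups acting on $\HH^n$.
\item If $k\ge2$ and $\tau=(\log k)/(n-1)$, then
$$2\tau-\log16\le E(n,k)\le D(n,k)\le2\tau+\log16.$$
\item If in addition $\tau\le1$, then
$\frac12\sqrt\tau\le E(n,k)\le7\sqrt\tau$.
\end{enumerate}
\end{theorem}

Thus $E(n,k)$ is determined up to an absolute multiplicative constant for
all $n$ and $k$, and $D(n,k)$ up to an absolute additive constant. The
examples in (1) have large rank; we do not determine the exact value of
$D(n,k)$ for a given $k$ when $n\ge3$. Theorem \ref{sharp} is proved in
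Section \ref{schottky section}.

In Section \ref{distant section} we extend the result on distant points
in \cite{cusped} to all dimensions and to variable curvature.

Since our argument does not pass through the sphere at infinity, it can
be applied to words of bounded length. This settles a second problem.
Shalen \cite{shalen} proved that for every positive $\lambda<\log3$ there
is a number $V_\lambda$ such that $\lambda$ is a Margulis number for
every orientable hyperbolic $3$-manifold of volume greater than
$V_\lambda$. His proof gives no value for $V_\lambda$ in general, and he
obtained an explicit one only for $\lambda<(\log3)/2$. In Section
\ref{relaxing section} we cover the whole range.

\begin{theorem}\label{effective}
Let $0<\lambda<\log3$. Set $\delta=\log3-\lambda$ and
$$L=\frac{4000}\delta\log\frac3\delta.$$
\begin{enumerate}
\item If $x$ and $y$ belong to a discrete, torsion-free group of
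orientation-preserving isometries of $\HH^3$, and each moves a given
point through a distance at most $\lambda$, then $x$ and $y$ satisfy a
non-trivial relation of length at most $L$.
\item If $M$ is a complete, orientable hyperbolic $3$-manifold with
$\vol M>\lambda L$, then $\lambda$ is a Margulis number for $M$.
\end{enumerate}
\end{theorem}

The notation used throughout is fixed in Section \ref{convention
section}, which also contains the estimates that we need for $\Phi_n$.

\section{General conventions}\label{convention section}

\begin{para}\label{groups}
Elements $\gamma_1,\ldots,\gamma_k$ of a group are {\it independent} if
they form a basis of a free subgroup. A group is {\it $k$-free} if each
of its subgroups that can be generated by $k$ elements is free. Any two
generators of a free group of rank $2$ form a basis. Hence two elements
of a $2$-free group either commute or are independent.

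In a free group with basis $x_1,\ldots,x_k$, a {\it letter} is one of the
$2k$ elements $x_i^{\pm1}$. We identify each element $w$ with the reduced
word that represents it, and write $|w|$ for its length.
\end{para}

\begin{para}\label{manifolds}
Riemannian manifolds are complete, connected and without boundary. A
discrete group of isometries of such a manifold acts properly
discontinuously, and hence acts freely if it is torsion-free. If $\mu$ is
a measure and $\gamma$ is an isometry, then $\gamma\mu$ is the measure
$A\mapsto\mu(\gamma^{-1}A)$. The closed ball of radius $R$ about $P$ is
denoted by $B(P,R)$.

Let $M=X/\Gamma$, where $X$ is the universal cover of $M$. A positive
number $\lambda$ is a {\it Margulis number} for $M$ if any two elements
of $\Gamma$ which move some point of $X$ through distances less than
$\lambda$ commute.
\end{para}

\begin{para}\label{caps}
We write $\nu=n-1$. Let $\sigma$ be the rotation-invariant probability
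measure on the unit sphere $S^{n-1}$, and let $\sigma(\theta)$ denote the
measure of a cap of angular radius $\theta$. Thus
$$\sigma(\theta)=\frac1{I_\nu}\int_0^\theta\sin^{\nu-1}u\,du,
\qquad\text{where}\qquad I_\nu=\int_0^\pi\sin^{\nu-1}u\,du.$$
Let $H$ be a half-space in $\HH^n$ at distance $d/2>0$ from a point $P$.
The directions at $P$ of the rays that meet $H$ form a cap whose radius
$\theta$ satisfies $\cos\theta=\tanh(d/2)$, or equivalently
$\sin\theta=\sech(d/2)$. The substitution $\cos u=\tanh t$ shows that
$I_\nu=\int_{-\infty}^\infty\sech^\nu t\,dt$ and that
$$\sigma(\theta)=\Phi_n(d).$$
The function $\Phi_n$ decreases strictly from $1/2$ to $0$.
\end{para}

\begin{lemma}\label{phi}
For every $d\ge0$ we have
\begin{enumerate}
\item $\dfrac1{\pi\nu}\sech^\nu(d/2)\le\Phi_n(d)\le
\dfrac12\sech^\nu(d/2)$;
\item $\Phi_n(d)\ge1/(1+e^{\nu d})$;
\item $\Phi_n(d)\ge\frac12-d\sqrt{\nu/(8\pi)}$;
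\item $\Phi_n(d)\ge\dfrac1{2\sqrt\pi}
\exp\big(-\tfrac12(1+\tfrac12d\sqrt\nu)^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $h=d/2$, and let $\theta\le\pi/2$ satisfy $\sin\theta=\sech h$. The
lower bound in (1) holds because $I_\nu\le\pi$ and
$$\int_0^\theta\sin^{\nu-1}u\,du\ge
\int_0^\theta\sin^{\nu-1}u\cos u\,du=\frac{\sin^\nu\theta}\nu.$$
The upper bound follows on integrating the inequality
$\sech^\nu(h+u)\le\sech^\nu h\,\sech^\nu u$ over $u\ge0$.

Since $\cosh(h+u)\le e^{d}\cosh(h-u)$, we have
$$\frac{\Phi_n(d)}{1-\Phi_n(d)}=
\frac{\int_0^\infty\sech^\nu(h+u)\,du}
{\int_0^\infty\sech^\nu(h-u)\,du}\ge e^{-\nu d},$$
which is (2).

Wallis's recursion $I_{\nu+2}=\nu I_\nu/(\nu+1)$ gives
$I_\nu I_{\nu+1}=2\pi/\nu$. As
$I_\nu\ge I_{\nu+1}\ge I_{\nu+2}\ge I_\nu/2$, it follows that
$$\sqrt{2\pi/\nu}\le I_\nu\le2\sqrt{\pi/\nu}.$$
Now (3) follows from $\frac12-\Phi_n(d)\le h/I_\nu$. To get (4), restrict
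the integral in the numerator of $\Phi_n(d)$ to the interval
$[h,h+\nu^{-1/2}]$, and use $\cosh t\le e^{t^2/2}$.
\end{proof}

\section{Free groups and paradoxical decompositions}
\label{algebra section}

This short section contains all the group theory needed for Theorem
\ref{main}. The argument is the classical proof that a free group of rank
at least $2$ is not amenable, with the error terms retained.

\begin{proof}[Proof of Proposition \ref{paradox}]
Set $F=\langle\gamma_1,\ldots,\gamma_k\rangle$. By \ref{manifolds}, the
map $X\to X/F$ is a covering map. It therefore has a Borel section, whose
image $\Delta$ meets each orbit exactly once. The sets $w\Delta$, for
$w\in F$, partition $X$.

For each letter $s$, let $X_s$ be the union of the sets $w\Delta$ as $w$
ranges over the reduced words that begin with $s$. The $2k$ sets $X_s$
are pairwise disjoint. Left multiplication by $s^{-1}$ maps the set of
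words beginning with $s$ onto the set of all words, including the empty
word, that do not begin with $s^{-1}$. Hence
$$s^{-1}X_s=X-X_{s^{-1}}.$$
It follows that
$$\|\mu-s\mu\|\ge(s\mu)(X_s)-\mu(X_s)=1-\mu(X_{s^{-1}})-\mu(X_s).$$
Taking $s=\gamma_1,\ldots,\gamma_k$ and summing, we find that
$$\sum_{i=1}^k\big(1-\|\mu-\gamma_i\mu\|\big)\le\sum_s\mu(X_s)\le1.$$
\end{proof}

\section{The main estimate}\label{estimate section}

We begin with a computation in hyperbolic space.

\begin{lemma}\label{radial}
For each $t>0$, let $u_t:[0,\infty)\to[0,\infty)$ be a non-increasing
function. Suppose that for each $P\in\HH^n$ the measure $\mu_{P,t}$ with
density $u_t(\dist(P,\cdot))$ is a probability measure, and that
$\mu_{P,t}(B(P,r))\to0$ as $t\to\infty$ for each fixed $r$. Then for all
$P,Q\in\HH^n$ we have
$$\lim_{t\to\infty}\|\mu_{P,t}-\mu_{Q,t}\|=1-2\Phi_n(\dist(P,Q)).$$
\end{lemma}

\begin{proof}
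We may assume that $d=\dist(P,Q)>0$. Let $H$ be the half-space consisting
of all points that are at least as close to $Q$ as to $P$. The density of
$\mu_{Q,t}$ is at least that of $\mu_{P,t}$ on $H$, and at most that of
$\mu_{P,t}$ off $H$. Reflection in $\partial H$ interchanges the two
measures. Therefore
$$\|\mu_{P,t}-\mu_{Q,t}\|=\mu_{Q,t}(H)-\mu_{P,t}(H)=1-2\mu_{P,t}(H).$$
Now $\dist(P,H)=d/2$. By \ref{caps}, the proportion of the sphere of
radius $r$ about $P$ that lies in $H$ tends to $\Phi_n(d)$ as
$r\to\infty$. Since $\mu_{P,t}$ is radial and its mass leaves every ball,
we have $\mu_{P,t}(H)\to\Phi_n(d)$.
\end{proof}

\begin{para}\label{heat}
Let $X$ be an $n$-manifold with $\Ric\ge-(n-1)$. For $P\in X$ and $t>0$,
let $\eta_{P,t}$ be the measure whose density is the heat kernel of $X$
with source $P$ at time $t$. Because the Ricci curvature is bounded
below, this is a probability measure. For every isometry $\gamma$ we have
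$\gamma\eta_{P,t}=\eta_{\gamma P,t}$.

We shall use the following comparison theorem of Kuwada and Sturm
\cite{ks}. It rests on the coupling of Brownian motions by reflection,
which is due in this setting to Kendall \cite{kendall} and Cranston
\cite{cranston}.

{\it If $P,Q\in X$ and $P',Q'\in\HH^n$ satisfy
$\dist(P,Q)=\dist(P',Q')$, then for every $t>0$ we have
$$\|\eta_{P,t}-\eta_{Q,t}\|\le\|\eta_{P',t}-\eta_{Q',t}\|,$$
where the measures on the right are defined by the heat kernel of
$\HH^n$.}
\end{para}

\begin{proof}[Proof of Proposition \ref{spread}]
If $X=\HH^n$, let $\mu_t$ be the restriction of volume to $B(P,t)$,
normalized to have mass $1$. The conclusion is then immediate from Lemma
\ref{radial}.

In general, set $\mu_t=\eta_{P,t}$. The heat kernel of $\HH^n$ is a
decreasing function of distance, and tends uniformly to $0$ as
$t\to\infty$. It thus satisfies the hypotheses of Lemma \ref{radial}. The
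conclusion follows from that lemma and from \ref{heat}, applied with
$Q=\gamma P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{paradox} to the measures $\mu_t$ of Proposition
\ref{spread}, and let $t\to\infty$. This gives $\sum2\Phi_n(d_i)\le1$.
\end{proof}

Note that for $X=\HH^n$ no external result has been used.

\section{Schottky groups and sharpness}\label{schottky section}

Fix $P\in\HH^n$, and identify the sphere at infinity with the unit
tangent sphere $S^{n-1}$ at $P$.

\begin{lemma}\label{schottky}
Let $C_1,\ldots,C_k$ be closed caps in $S^{n-1}$, of positive radii, such
that the $2k$ caps $\pm C_1,\ldots,\pm C_k$ are pairwise disjoint. Then
there is a classical Schottky group with basis
$\gamma_1,\ldots,\gamma_k$ such that
$\Phi_n(\dist(P,\gamma_iP))=\sigma(C_i)$ for each $i$.
\end{lemma}

\begin{proof}
Let $H_i^\pm$ be the closed half-space bounded at infinity by $\pm C_i$.
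These half-spaces are pairwise disjoint and do not contain $P$. By
\ref{caps}, both $H_i^+$ and $H_i^-$ lie at distance $d_i/2$ from $P$,
where $\Phi_n(d_i)=\sigma(C_i)$. The common perpendicular to their
boundaries passes through $P$. Let $\gamma_i$ be the translation through
the distance $d_i$ along this perpendicular, in the direction of $H_i^+$.
It maps the closure of $\HH^n-H_i^-$ onto $H_i^+$. By the ping-pong
lemma, the $\gamma_i$ freely generate a discrete group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By the Vitali covering theorem, an open hemisphere contains finitely many
disjoint closed caps whose total measure is as close to $1/2$ as we
please. Applying Lemma \ref{schottky} to these caps proves (1).

For the lower bounds in (2) and (3), take $X$, $P$ and
$\gamma_1,\ldots,\gamma_k$ as in Theorem \ref{main}, and set
$d=\max d_i$. Then
\begin{equation}\label{max}
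\Phi_n(d)\le\frac1{2k}.
\end{equation}
By Lemma \ref{phi}(1) and the inequality $\nu\le2\pi^{\nu-1}$, we have
$$e^{\nu d/2}\ge\cosh^\nu(d/2)\ge\frac{2k}{\pi\nu}\ge\frac k{\pi^\nu}.$$
Hence $d\ge2\tau-2\log\pi\ge2\tau-\log16$.

If $\log k\le6$, then since $k\ge2$, Lemma \ref{phi}(3) and (\ref{max})
give
$$d\sqrt\nu\ge\sqrt{\pi/2}\ge\tfrac12\sqrt6\ge\tfrac12\sqrt{\log k}.$$
If $\log k\ge6$, then Lemma \ref{phi}(4) and (\ref{max}) give
$$d\sqrt\nu\ge2\sqrt{2\log k-\log\pi}-2\ge2\sqrt{\log k}-2
\ge\sqrt{\log k}.$$
In either case $d\ge\frac12\sqrt\tau$.

For the upper bound in (2), set $d=2\tau+\log16$, and let $\theta<\pi/2$
satisfy $\sigma(\theta)=\Phi_n(d)$. We have $\cosh(d/2)\ge2k^{1/\nu}$, so
Lemma \ref{phi}(1) gives $\sigma(\theta)\le2^{-n}/k$. Choose a maximal
family of pairwise disjoint closed caps $\pm C_1,\ldots,\pm C_{k'}$ of
radius $\theta$. By maximality, the concentric caps of radius $2\theta$
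cover the sphere. Since $\sin2u\le2\sin u$, we have
$\sigma(2\theta)\le2^\nu\sigma(\theta)$, and so
$$1\le2k'\sigma(2\theta)\le2^nk'\sigma(\theta)\le k'/k.$$
Thus $k'\ge k$, and Lemma \ref{schottky} shows that $D(n,k)\le d$. The
inequality $E(n,k)\le D(n,k)$ is trivial.

Finally, suppose that $\tau\le1$, and set $j=\lceil\log k\rceil$. Then
$1\le j\le\nu$ and $j\le2\log k$. Let $Y$ be $\HH^{j+1}$ with all
distances multiplied by $\sqrt{j/\nu}$. The Ricci curvature of $Y$ is
$-\nu$, so the $n$-manifold $Y\times\RR^{\nu-j}$ has $\Ric\ge-(n-1)$.
Letting a Schottky group act on the first factor, and applying (2) in
dimension $j+1$, we get
$$E(n,k)\le\sqrt{j/\nu}\,D(j+1,k)\le\sqrt{2\tau}\,(2+\log16)
\le7\sqrt\tau.$$
\end{proof}

\section{Distant points and $k$-freeness}\label{distant section}

The following result generalizes \cite[Proposition 6.1]{cusped}, which
concerns hyperbolic $3$-manifolds. The proof follows the one given there,
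with Theorem \ref{main} as the geometric input. It uses
\cite[Proposition 5.2]{cusped}, which says the following. If a group is
$k$-free but not free, and $T$ is an independent subset of a finite
generating set with $|T|\le k$, then $T$ extends to an independent subset
of that generating set having exactly $k$ elements.

\begin{proposition}\label{distant}
Let $M$ be a closed Riemannian $n$-manifold with $\Ric\ge-(n-1)$, such
that $\pi_1(M)$ is $k$-free but not free. Let $N\subset M$ be a non-empty
compact set whose preimage in the universal cover is connected. Let
$P\in M$, let $0\le j\le k$, and suppose that $j$ independent elements of
$\pi_1(M,P)$ are represented by loops of lengths
$\lambda_1,\ldots,\lambda_j$. Then $\rho=\max_{Q\in N}\dist(P,Q)$
satisfies
$$(k-j)\Phi_n(2\rho)+\sum_{i=1}^j\Phi_n(\lambda_i)\le\frac12.$$
\end{proposition}

\begin{proof}
Write $M=X/\Gamma$, where $X$ is the universal cover. Let $\widetilde P$
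be a lift of $P$, let $\widetilde N$ be the preimage of $N$, and set
$B=B(\widetilde P,\rho)$. Let $S$ be the finite set of all elements of
$\Gamma$ that move $\widetilde P$ through a distance at most $2\rho$, and
set $\Gamma_0=\langle S\rangle$.

As $\gamma\Gamma_0$ ranges over the left cosets of $\Gamma_0$, the sets
$\gamma\Gamma_0B$ form a locally finite family of closed sets covering
$\widetilde N$. They are pairwise disjoint, since $B\cap gB\ne\emptyset$
implies $g\in S$. The connected set $\widetilde N$ therefore lies in one
of them. As $\widetilde N$ is non-empty and $\Gamma$-invariant, there is
only one coset. Thus $S$ generates $\Gamma$.

Let $T\subset\Gamma$ consist of the $j$ given independent elements.
Applying the result quoted above to the generating set $T\cup S$, we can
extend $T$ to an independent set by adjoining $k-j$ elements of $S$. The
conclusion now follows from Theorem \ref{main}, since $\Phi_n$ is
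decreasing.
\end{proof}

\begin{corollary}\label{consequences}
Let $M$ be a Riemannian $n$-manifold with $\Ric\ge-(n-1)$.
\begin{enumerate}
\item If $\pi_1(M)$ is $2$-free, then $\Phi_n^{-1}(1/4)$ is a Margulis
number for $M$. This number is at least $\sqrt{\pi/(2n-2)}$.
\item If $M$ is closed, and $\pi_1(M)$ is $k$-free but not free, then for
every $P\in M$ there is a point $Q\in M$ with
$\dist(P,Q)\ge\frac12\Phi_n^{-1}(1/(2k))$. For $n=3$ this bound is
$\frac12\log(2k-1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (1) follows from \ref{groups}, Theorem \ref{main} and Lemma
\ref{phi}(3). Assertion (2) is the case $N=M$, $j=0$ of Proposition
\ref{distant}.
\end{proof}

\section{Relaxing the hypothesis of freeness}\label{relaxing section}

We now prove Theorem \ref{effective}. The first step is a version of
Proposition \ref{paradox} in which freeness and discreteness are replaced
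by a bound on the number of words of a given length that return near the
base point. The sets $X_s$ are replaced by functions $p_s$ built from
exponentially weighted sums. Such sums are the basis of Patterson's
construction, as used in \cite{paradoxical}; here they are truncated.

\begin{proposition}\label{truncated}
Let $\gamma_1,\ldots,\gamma_k$ be isometries of a Riemannian manifold
$X$, and let the free group $F$ with basis $x_1,\ldots,x_k$ act on $X$ by
$x_i\mapsto\gamma_i$. Let $B=B(P,R)$ be a ball in $X$, let $m$ be a
positive integer, and let $\alpha>0$. Let $N$ denote the number of
elements $w\in F$ such that $|w|=m$ and $\dist(P,wP)\le2R$. If
$N\le\alpha e^{\alpha m}$, then
$$(1-4\alpha)\sum_{i=1}^k\vol(B\cap\gamma_iB)\le\vol B.$$
\end{proposition}

\begin{proof}
Define $f(w)=e^{-\alpha|w|}$ if $|w|\le m$, and $f(w)=0$ otherwise. For
$z\in B$, set
$$A_z=\{w\in F:wz\in B\}\qquad\text{and}\qquad
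Z(z)=\sum_{w\in A_z}f(w).$$
Since $1\in A_z$, we have $Z(z)\ge1$. Every $w\in A_z$ satisfies
$\dist(P,wP)\le2R$. Hence $A_z$ contains at most $N$ words of length $m$,
and these contribute at most $Ne^{-\alpha m}\le\alpha$ to $Z(z)$.

For each letter $s$, let $Z_s(z)$ be the contribution to $Z(z)$ of the
words that end with $s$, and set $p_s(z)=Z_s(z)/Z(z)$. The $p_s$ are
non-negative Borel functions on $B$, and $\sum_sp_s\le1$. We claim that
\begin{equation}\label{pair}
p_s(z)+p_{s^{-1}}(sz)\ge1-4\alpha
\qquad\text{whenever $z$ and $sz$ lie in $B$.}
\end{equation}

To see this, consider the bijection $w\mapsto w'=ws^{-1}$ from $A_z$ to
$A_{sz}$. The lengths of $w$ and $w'$ differ by $1$. Thus
$f(w')\le e^\alpha f(w)$, except possibly when $|w'|=m$. It follows that
$$Z(sz)\le e^\alpha Z(z)+\alpha\le e^{2\alpha}Z(z).$$
If $w$ does not end with $s$, then $w'$ ends with $s^{-1}$, and
$f(w')=e^{-\alpha}f(w)$ unless $|w|=m$. It follows that
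$$Z_{s^{-1}}(sz)\ge e^{-\alpha}\big(Z(z)-Z_s(z)\big)-\alpha.$$
Combining these estimates with $Z(z)\ge1$, we get
$$p_{s^{-1}}(sz)\ge e^{-2\alpha}\frac{Z_{s^{-1}}(sz)}{Z(z)}
\ge e^{-3\alpha}(1-p_s(z))-\alpha.$$
The left side of (\ref{pair}) is therefore at least
$e^{-3\alpha}-\alpha\ge1-4\alpha$, as claimed.

Now take $s=x_i$ and integrate (\ref{pair}) over $B\cap\gamma_i^{-1}B$.
As $\gamma_i$ preserves volume, we obtain
$$(1-4\alpha)\vol(B\cap\gamma_iB)\le\int_B(p_{x_i}+p_{x_i^{-1}}).$$
Summing over $i$ completes the proof.
\end{proof}

\begin{lemma}\label{overlap}
Let $0<\lambda<\log3$, set $\delta=\log3-\lambda$ and
$R=\log(11/\delta)$, and let $B=B(P,R)\subset\HH^3$. If $\gamma$ is an
isometry with $\dist(P,\gamma P)\le\lambda$, then
$$\vol(B\cap\gamma B)\ge\Big(\frac12+\frac\delta4\Big)\vol B.$$
\end{lemma}

\begin{proof}
We may assume that $h=\frac12\dist(P,\gamma P)$ is positive. Let $H$ be
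the half-space of points at least as close to $\gamma P$ as to $P$. By
symmetry, $\vol(B\cap\gamma B)=2\vol(B\cap H)$. The proportion of the
sphere of radius $r$ about $P$ that lies in $H$ is
$$\max\big(0,\tfrac12(1-\tanh h\coth r)\big).$$
Integrating against $4\pi\sinh^2r\,dr$, and using
$\vol B=\pi(\sinh2R-2R)$, we find that
$$\frac{\vol(B\cap\gamma B)}{\vol B}\ge1-q\tanh(\lambda/2),
\qquad\text{where}\qquad q=\frac{\cosh2R-1}{\sinh2R-2R}.$$

Since $\delta<3/2$, we have
$$\frac{\sinh2R}{2R}\ge\cosh R\ge\frac{11}{2\delta}\ge1+\frac4\delta.$$
Therefore
$$q-1=\frac{2R-1+e^{-2R}}{\sinh2R-2R}\le\frac{2R}{\sinh2R-2R}
\le\frac\delta4.$$
The function $\tanh(t/2)$ takes the value $1/2$ at $t=\log3$, and its
derivative is at least $3/8$ on $[0,\log3]$. Hence
$\tanh(\lambda/2)\le\frac12-\frac38\delta$. It follows that
$q\tanh(\lambda/2)\le\frac12-\frac14\delta$, which proves the lemma.
\end{proof}

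\begin{para}\label{quoted}
We shall need two known results. The first is Meyerhoff's theorem
\cite{meyerhoff} that $0.104$ is a Margulis number for every orientable
hyperbolic $3$-manifold. The second is the following estimate of Shalen
\cite{shalen}.

{\it Let $M=\HH^3/\Gamma$ be an orientable hyperbolic $3$-manifold, and
let $0<\lambda<\log3$. Suppose that non-commuting elements $x,y\in\Gamma$
move some point through distances less than $\lambda$, and that
$W(x,y)=1$ for some non-trivial reduced word $W$. Then
$\vol M<\lambda(|W|-2)$.}

The way in which Meyerhoff's theorem is used below to count words is also
adapted from \cite{shalen}.
\end{para}

\begin{proof}[Proof of Theorem \ref{effective}]
Let $P$ be the given point in (1). Set
$$\ell=\log(3/\delta),\qquad\alpha=\delta/16,\qquad R=\log(11/\delta),
\qquad m=\lceil480\ell/\delta\rceil.$$
Since $\delta<\log3$, we have $\ell>1$ and $\ell/\delta>0.9$. Hence
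$8m\le L$. We assume that $x$ and $y$ satisfy no non-trivial relation of
length at most $8m$, and derive a contradiction. Let the free group $F$
of rank $2$ act through $x$ and $y$, and define $N$ as in Proposition
\ref{truncated}.

By Lemma \ref{overlap}, the ball $B=B(P,R)$ satisfies
$$(1-4\alpha)\big(\vol(B\cap xB)+\vol(B\cap yB)\big)\ge
\Big(1-\frac\delta4\Big)\Big(1+\frac\delta2\Big)\vol B>\vol B.$$
Proposition \ref{truncated} therefore implies that
\begin{equation}\label{many}
N>\alpha e^{\alpha m}.
\end{equation}

To bound $N$ from above, choose a maximal set of points of $B(P,2R)$ at
mutual distances at least $0.052$. The open balls of radius $0.052$ about
these points cover $B(P,2R)$. The open balls of radius $0.026$ about them
are disjoint and lie in $B(P,2R+0.026)$. A ball of radius $r$ in $\HH^3$
has volume between $4\pi r^3/3$ and $(\pi/2)e^{2r}$, so the number of
points is at most
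$$\frac{(\pi/2)e^{4R+0.052}}{(4\pi/3)(0.026)^3}
<22500\Big(\frac{11}\delta\Big)^4<3.3\cdot10^8\delta^{-4}.$$

Consider the words $w$ of length $m$ for which $wP$ lies in a given ball
of the covering, and fix one such word $w_0$. The elements $w_0^{-1}w$
have length at most $2m$, and move $P$ through distances less than
$0.104$. By Meyerhoff's theorem they act as commuting isometries. The
commutator of any two of them has length at most $8m$, so by our
assumption they commute in $F$. They therefore lie in a cyclic subgroup
of $F$. Such a subgroup contains at most $4m+1\le5m$ elements of length
at most $2m$. We conclude that
\begin{equation}\label{few}
N\le1.65\cdot10^9m\delta^{-4}.
\end{equation}

Set $t=\alpha m$, and note that $\delta^{-6}=e^{6\ell}/729$. From
(\ref{many}) and (\ref{few}) we get
$$\frac{e^t}t<256\cdot1.65\cdot10^9\delta^{-6}
<5.8\cdot10^8e^{6\ell},$$
so that $t-\log t<6\ell+20.2$. On the other hand, $t\ge30\ell$, and
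$t-\log t$ is increasing for $t\ge1$. Using $\log\ell\le\ell-1$ and
$\ell>1$, we find that
$$t-\log t\ge30\ell-\log30-\log\ell\ge29\ell-2.5>6\ell+20.2.$$
This contradiction proves (1).

Finally, suppose that $\lambda$ is not a Margulis number for
$M=\HH^3/\Gamma$. Then there are non-commuting elements of $\Gamma$ that
move some point through distances less than $\lambda$. By (1) they
satisfy a non-trivial relation of length at most $L$, and by \ref{quoted}
we have $\vol M<\lambda L$. This proves (2).
\end{proof}

\begin{remark}
The explicit bound in \cite{shalen} has the form
$O(\epsilon^{-1}\log(1/\epsilon))$ with $\epsilon=\log3-2\lambda$.
Theorem \ref{effective} has the same form, with $\log3-\lambda$ in place
of $\epsilon$. The factor of $2$ that is gained is the same one that
separates Theorem \ref{main} from (\ref{entropy}). We have not tried to
optimize the constant $4000$, and for small $\lambda$ the bound in
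\cite{shalen} remains the better one.
\end{remark}

\end{document}
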